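\documentclass[12pt]{amsart}
\usepackage{geometry,amssymb,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{open}[thm]{Open question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Per}{\operatorname{Per}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\step}[1]{\medbreak{\it #1}}

\begin{document}

\title[Fourth order Allen-Cahn equation in $\R^N$]{Gibbons' and De Giorgi's conjectures for the fourth order Allen-Cahn equation in $\R^N$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for $N\ge2$ and $\beta\ge0$, Gibbons' conjecture holds for the equation $\Delta^2u-\beta\Delta u=u-u^3$ in $\R^N$ if and only if $\beta\ge\sqrt8$. No bound on the solution is assumed: for $\beta\ge\sqrt8$, every entire solution ranges in $[-1,1]$. In the same range we prove the analogue of De Giorgi's conjecture for $N\le3$, and for $N\le8$ when the solution tends pointwise to $\pm1$ in the direction of monotonicity. We also classify the minimizers for $N\le7$.
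\end{abstract}

\maketitle

\section{Introduction and main results}

This paper deals with entire solutions of
\begin{equation}\label{eq}
\Delta^2u-\beta\Delta u=u-u^3\quad\text{in }\R^N,
\end{equation}
where $\beta\ge0$. This is the stationary form of the extended Fisher-Kolmogorov equation of Dee and van Saarloos~\cite{ds}, a model for systems with two stable phases $u=\pm1$. Its energy is
$$J(v,\Omega)=\int_\Omega\Big(\frac12|D^2v|^2+\frac\beta2|\nabla v|^2+W(v)\Big),\qquad W(s)=\frac{(1-s^2)^2}{4}.$$
After scaling, its formal limit as $\beta\to+\infty$ is the Allen-Cahn equation
\begin{equation}\label{ac}
-\Delta u=u-u^3\quad\text{in }\R^N.
\end{equation}
By a solution of~\eqref{eq} we always mean a function in $C^4(\R^N)$, with no restriction on its growth. It is called one-dimensional if it is a function of $x\cdot e$ for some unit vector~$e$. We write $x=(x',x_N)$.

De Giorgi conjectured that bounded solutions of~\eqref{ac} with $u_{x_N}>0$ are one-dimensional if $N\le8$. This was proved for $N=2$ in~\cite{gg}, for $N=3$ in~\cite{ac}, and by Savin~\cite{s} for $N\le8$ under the condition
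\begin{equation}\label{pointwise}
\lim_{x_N\to\pm\infty}u(x',x_N)=\pm1\quad\text{for every }x'\in\R^{N-1}.
\end{equation}
Recent preprints remove~\eqref{pointwise} for $N=4$~\cite{cfffs,llw} and for $N\le8$~\cite{oai}. Counterexamples exist for $N\ge9$~\cite{dpkw}. Gibbons' conjecture, proved in~\cite{bbg,bhm,f}, gives the same conclusion in every dimension and without monotonicity, provided that
\begin{equation}\label{uniform}
\lim_{x_N\to\pm\infty}u(x',x_N)=\pm1\quad\text{uniformly in }x'\in\R^{N-1}.
\end{equation}

The study of these questions for~\eqref{eq} was initiated by Bonheure and Hamel~\cite{bh}. They proved that a solution satisfying~\eqref{uniform} is one-dimensional if $\beta\ge\sqrt8$ and $\|u\|_{L^\infty(\R^N)}<\sqrt5$, or more generally $\|u\|_{L^\infty(\R^N)}<\sqrt{1+\beta^2/2}$. They asked whether this bound is needed, and whether non-planar fronts exist when $0\le\beta<\sqrt8$. They also stated the following conjecture.

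\begin{conj}[{\cite[Conjecture 1.2]{bh}}]\label{conj}
If $\beta\ge\sqrt8$ and $N\le8$, every bounded solution of~\eqref{eq} with $u_{x_N}>0$ is one-dimensional.
\end{conj}

Our first result answers both questions, and so settles Gibbons' conjecture for all $\beta\ge0$.

\begin{thm}\label{thG}
{\rm(i)} If $N\ge1$ and $\beta\ge\sqrt8$, every solution of~\eqref{eq} satisfying~\eqref{uniform} depends on $x_N$ only, and $u_{x_N}>0$.

{\rm(ii)} If $N\ge2$ and $0\le\beta<\sqrt8$, there is a solution of~\eqref{eq} which satisfies~\eqref{uniform} and is not one-dimensional. It depends only on $(x_1,x_N)$, is periodic in $x_1$, and satisfies $\|u\|_{L^\infty(\R^N)}<\sqrt5$.
\end{thm}

Part (ii) gives a positive answer to~\cite[Open question 1.3]{bh}. Two-dimensional solutions of extended Fisher-Kolmogorov systems were built by Smyrnelis~\cite{sm} under a separation hypothesis on the minimal heteroclinics. Ours have a different origin: they bifurcate from an unstable front with three transitions. Part (i) rests on the following universal bounds.

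\begin{thm}\label{thB}
Let $N\ge1$ and $\beta\ge0$. Every solution of~\eqref{eq} is bounded. If $\beta>0$, then $u^2\le1+\beta^{-1}\sqrt{8/27}$. If $\beta\ge\sqrt8$, then $|u|\le1$.
\end{thm}

In~\cite[Open question 3.9]{bh} the bounds $|u|\le1$ for $\beta\ge\sqrt8$ and $|u|\le\sqrt2$ for $\beta>0$ are conjectured. We obtain the first one, and the second one for $\beta\ge\sqrt{8/27}$. We can also drop the hypothesis $\inf u>-1$ from the Liouville theorem~\cite[Theorem 1.5]{bh}.

\begin{thm}\label{thL}
Let $N\ge1$ and $\beta\ge\sqrt8$. If a solution of~\eqref{eq} tends to $1$ (resp.\ $-1$) as $|x_N|\to+\infty$, uniformly in $x'$, then it is constant.
\end{thm}

We next turn to Conjecture~\ref{conj}, of which no case with $N\ge2$ seems to have been known. A solution with $u_{x_N}>0$ has two profiles $u^\pm(x')=\lim_{x_N\to\pm\infty}u(x',x_N)$.

\begin{thm}\label{thDG}
Let $\beta\ge\sqrt8$, $2\le N\le8$, and let $u$ be a solution of~\eqref{eq} with $u_{x_N}>0$. If each of $u^+$ and $u^-$ depends on at most two variables in some orthonormal coordinates, then $u$ is one-dimensional. In particular, Conjecture~\ref{conj} is true for $N\le3$, and it is true for $N\le8$ under the assumption~\eqref{pointwise}.
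\end{thm}

For~\eqref{ac}, this condition on the profiles was introduced by Farina and Valdinoci~\cite{fv}. We call a solution $u$ a minimizer if $J(u,B)\le J(u+\varphi,B)$ for every ball $B$ and every $\varphi\in C_c^\infty(B)$. Replacing $|D^2v|^2$ by $(\Delta v)^2$ in $J$ gives the same notion. Theorem~\ref{thDG} is deduced from the counterpart of Savin's classification.

\begin{thm}\label{thM}
Let $\beta\ge\sqrt8$ and let $u$ be a minimizer. If $2\le N\le7$, or if $N=8$ and $u_{x_N}\ge0$, then $u$ is one-dimensional.
\end{thm}

As in~\cite{s}, we show that a vertical rescaling of the transition region converges to a harmonic graph. We do not, however, prove a Harnack inequality for the level sets. Compactness comes instead from choosing the least flat ball among all centers and radii, in the spirit of Simon's proof of the Schauder estimates~\cite{si}. We do not obtain Conjecture~\ref{conj} in full, and the following remains open.

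\begin{open}{\rm
Can the condition on the profiles in Theorem~\ref{thDG} be removed for $4\le N\le8$? Does the conclusion fail for $N\ge9$?}
\end{open}

\noindent{\bf Outline.} Section~\ref{sec1d} is concerned with one-dimensional solutions, and shows that the minimizing kink is nondegenerate for $0\le\beta<\sqrt8$. Theorem~\ref{thB} is proved in Section~\ref{secB}. Section~\ref{secR} contains a sliding argument which gives Theorems~\ref{thG}(i) and~\ref{thL}. The fronts of Theorem~\ref{thG}(ii) are constructed in Section~\ref{secN}. Lastly, Theorems~\ref{thM} and~\ref{thDG} are proved in Section~\ref{secM}.

\section{The $1D$ case}\label{sec1d}

The equation
\begin{equation}\label{ode}
F(u):=u''''-\beta u''+u^3-u=0
\end{equation}
is discussed at length in~\cite{pt}. For $\beta\ge\sqrt8$ its bounded solutions behave like those of the second order equation~\cite{vdb}. For $0\le\beta<\sqrt8$ the equilibria $\pm1$ are saddle-foci, and there are many kinks with several transitions~\cite{kkv,pt}.

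For every $\beta\ge0$ we fix a minimizer $\phi$ of $J(\cdot,\R)$ among the odd functions in $H^2_{loc}(\R)$, see~\cite{ptv}. It exists by the direct method, since a bound on $J$ controls the $H^2$ norm on every unit interval. For the same reason $\phi$ is Lipschitz, so $W(\phi)\to0$ at infinity, and up to a change of sign $\phi(\pm\infty)=\pm1$. By parity, $\phi$ solves~\eqref{ode}. The equilibria being hyperbolic, $1-\phi^2$ and all derivatives of $\phi$ decay exponentially. We set
$$P=\partial^4-\beta\partial^2+2,\qquad V=3(1-\phi^2),$$
so that $F'(\phi)=P-V$ and $P\phi'=V\phi'$.

\begin{lem}\label{nondeg}
Let $0\le\beta<\sqrt8$. Then $\|\phi\|_{L^\infty}<\sqrt5$, and there are $c,C>0$ such that
$$\langle(P-V)z,z\rangle\ge c\|z\|_{H^2}^2-C\Big(\int_\R z\phi'\Big)^2\quad\text{for all }z\in H^2(\R).$$
\end{lem}

\begin{proof}
{\it Step 1: energy estimates.} Put $A=\int(\phi'')^2$, $B=\int(\phi')^2$ and $D=\int W(\phi)$. Minimality with respect to dilations gives $D=\frac32A+\frac\beta2B$. Comparing with $\tanh(x/2)$, we get
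$$\frac43D+\frac\beta3B=J(\phi,\R)\le\frac{11}{15}+\frac\beta3,\quad\text{that is,}\quad D\le\frac{11}{20}+\frac\beta4(1-B).$$
In particular $D<4/3$. Since $BD\ge\big(\int_{-1}^1\sqrt W\big)^2=4/9$, we have $B\ge1/3$, whence
\begin{equation}\label{Dbound}
D\le\frac{11}{20}+\frac\beta6<\frac98,\qquad A\le\frac23D<\frac34.
\end{equation}
If $|\phi|$ had a maximum $\ge\sqrt5$ at $x_0$, Taylor's formula would give $|\phi|\ge\sqrt5-\sqrt{A/3}>\sqrt3$ on $[x_0-1,x_0+1]$. Then $D\ge2$, which is false.

\step{Step 2: a Birman-Schwinger estimate.} Let $p(\xi)=\xi^4+\beta\xi^2+2$ and $s=\beta+2\sqrt2\in[2\sqrt2,4\sqrt2]$. Differentiating the identity
$$\frac1{2\pi}\int_\R\frac{d\xi}{\xi^4+\beta\xi^2+m}=\frac1{2\sqrt m\,(\beta+2\sqrt m)^{1/2}}$$
at $m=2$ yields $\frac1{2\pi}\int p^{-2}=(s+\sqrt2)/(8\sqrt2\,s^{3/2})$. By~\eqref{Dbound}, $\int V^2=36D\le6(s+\frac12)$. Consider the self-adjoint operator $T=P^{-1/2}VP^{-1/2}$ on $L^2(\R)$. By the Cauchy-Schwarz inequality and Plancherel's theorem, its Hilbert-Schmidt norm satisfies
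\begin{align*}
\|T\|_{HS}^2&=\frac1{4\pi^2}\iint\frac{|\widehat V(\xi-\eta)|^2}{p(\xi)p(\eta)}\,d\xi\,d\eta\le\Big(\int V^2\Big)\Big(\frac1{2\pi}\int p^{-2}\Big)\\
&\le\frac3{4\sqrt2}\Big(s^{1/2}+\frac{\sqrt2+1/2}{s^{1/2}}+\frac1{\sqrt2\,s^{3/2}}\Big)\le\frac3{4\sqrt2}\,(2.38+1.14+0.15)<2.
\end{align*}
Now $P^{1/2}\phi'$ is an eigenfunction of $T$ with eigenvalue $1$. Hence $T$ has norm less than $1$ on its orthogonal complement. Write $z=z_0+\alpha\phi'$ with $\langle Pz_0,\phi'\rangle=0$. Then $\langle(P-V)z,z\rangle=\langle(P-V)z_0,z_0\rangle\ge c\|z_0\|_{H^2}^2$, while $|\alpha|\le C(\|z_0\|_{L^2}+|\int z\phi'|)$. The conclusion follows.
\end{proof}

For $0\le\beta<\sqrt8$, the roots of $t^4-\beta t^2+2$ are $\pm\mu$ and $\pm\bar\mu$, where $\mu=a+ib$ with $a,b>0$. By Poincar\'e's linearization theorem, applied on the two-dimensional stable manifold of the equilibrium $1$, there is a complex number $c_0\ne0$ such that
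\begin{equation}\label{tail}
\phi(x)=1-\Re(c_0e^{-\mu x})+O(e^{-2ax})\quad\text{as }x\to+\infty,
\end{equation}
and this expansion can be differentiated. Write $P=(\partial+\mu)q(\partial)$ with $q(t)=(t-\mu)(t^2-\bar\mu^2)$. Since $V\phi'=P\phi'$ is even and $q(-\bar\mu)=0$, we find
\begin{equation}\label{I}
I:=\int_\R e^{-\mu y}V\phi'\,dy=\int_\R\big(e^{\mu y}q(\partial)\phi'\big)'\,dy=\frac{c_0\,\mu\,q(-\mu)}2\ne0.
\end{equation}

\section{A priori bounds}\label{secB}

Solutions of~\eqref{eq} are smooth, and $v=\Delta u$ satisfies $\Delta v=\beta v+u-u^3$. We apply the maximum principle to convex functions of the pair $(u,v)$, as in the theory of invariant regions~\cite{we}.

When $\beta\ge\sqrt8$ we also use the factorization from~\cite{bh}. Let $\lambda_1,\lambda_2>0$ satisfy $\lambda_1+\lambda_2=\beta$ and $\lambda_1\lambda_2=2$. Then~\eqref{eq} reads
\begin{equation}\label{system}
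u-\lambda_1^{-1}\Delta u=w,\qquad w-\lambda_2^{-1}\Delta w=\frac{3u-u^3}2.
\end{equation}
Let $G_i$ be the kernel of $(1-\lambda_i^{-1}\Delta)^{-1}$ and let $K=G_1*G_2$. These kernels are positive and radial, have integral one, and decay exponentially.

\begin{proof}[Proof of Theorem~\ref{thB}]
{\it Step 1: boundedness.} Fix $x_0\in\R^N$ and a cut-off function $0\le\eta\le1$, equal to $1$ in $B_1(x_0)$ and supported in $B_2(x_0)$. Constants in this step do not depend on $u$ or $x_0$. Multiplying~\eqref{eq} by $u\eta^8$ and integrating by parts twice in the first term, we get
$$\int(v^2+u^4)\eta^8\le\frac12\int v^2\eta^8+C\int|\nabla u|^2\eta^6+C\int u^2\eta^4.$$
For any $\eps>0$ we have
$$\int|\nabla u|^2\eta^6=-\int uv\,\eta^6+\frac12\int u^2\Delta(\eta^6)\le\eps\int v^2\eta^8+C_\eps\int u^2\eta^4$$
and $u^2\eta^4\le\eps u^4\eta^8+1/\eps$. Hence $\Psi=1+v^2/2+u^4/4$ satisfies $\int_{B_1(x_0)}\Psi\le C$. Moreover,
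$$\Delta\Psi\ge v\Delta v+u^3v=\beta v^2+uv\ge-\Psi.$$
The local maximum principle~\cite[Theorem 9.20]{gt} gives $\Psi(x_0)\le C$. So $u$ and $\Delta u$ are bounded, and by interior estimates all derivatives of $u$ are bounded. In particular, any sequence of translates of $u$ has a subsequence converging in $C^\infty_{loc}$ to a solution.

\step{Step 2: the explicit bound.} Let $\beta>0$ and $\kappa=2/(3\sqrt3\,\beta)$, so that $|s-s^3|\le\beta\kappa$ on $[-1,1]$. Define
$$\Phi=\frac{v^2}2+\frac{(u^2-1)_+^2}4.$$
The last term is a convex $C^{1,1}_{loc}$ function of $u$. Therefore, almost everywhere,
$$\Delta\Phi\ge\beta v^2\ \text{ in }\{|u|\ge1\},\qquad\Delta\Phi\ge\beta|v|\,(|v|-\kappa)\ \text{ in }\{|u|<1\}.$$
Assume that $\sup\Phi>\kappa^2/2$. Replacing $u$ by a limit of translates, we may assume that the supremum is attained. In the open set $\{\Phi>\kappa^2/2\}$ one has $|v|>\kappa$ wherever $|u|<1$, so $\Phi$ is subharmonic there. By the strong maximum principle, $\Phi$ is constant in $\R^N$. The two inequalities then force $|u|\ge1$ and $v=0$ everywhere. The equation gives $|u|=1$, so $\Phi=0$, a contradiction. Thus $\Phi\le\kappa^2/2$, and $u^2\le1+\sqrt2\,\kappa=1+\beta^{-1}\sqrt{8/27}$.

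\step{Step 3: the case $\beta\ge\sqrt8$.} By Step 2, $|u|\le2$, whence $|3u-u^3|\le2$. Since $u$ and $w$ are bounded,~\eqref{system} gives $u=K*(3u-u^3)/2$. Therefore $|u|\le1$.
\end{proof}

\section{Proof of the rigidity results}\label{secR}

In this section $\beta\ge\sqrt8$. Define $g(s)=(3s-s^3)/2$ for $|s|\le1$ and $g(s)=\pm1$ for $\pm s\ge1$. This function is $C^1$ and nondecreasing, with $g'>0$ in $(-1,1)$ and $g'(s)\le1/2$ for $|s|\ge5/6$. By Theorem~\ref{thB}, every solution satisfies
\begin{equation}\label{integral}
u=K*g(u),\qquad w=G_2*g(u),\qquad|u|\le1,\qquad|w|\le1.
\end{equation}
We fix $\tau=9/10$. The following statement is more general than Theorem~\ref{thG}(i), and it will be needed again in Section~\ref{secM}.

\begin{thm}\label{thS}
Let $u$ be a solution and $e$ a unit vector. Assume that for every $\eps>0$ there is $C_\eps$ such that
\begin{equation}\label{sublinear}
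u(x)\le\tau\ \text{ and }\ u(y)\ge-\tau\quad\Longrightarrow\quad(x-y)\cdot e\le\eps|x-y|+C_\eps.
\end{equation}
Then $u$ is a nondecreasing function of $x\cdot e$.
\end{thm}

The proof uses the sliding method, as in~\cite{bhm,bh}. Sliding is also the last step of the flatness arguments in~\cite{dsv,wa}. We begin with three consequences of~\eqref{integral}.

\begin{lem}\label{comp}
Let $u$, $u_1$ and $u_2$ be solutions.

{\rm(a)} If $u_1\ge u_2$, with equality at some point, then $u_1\equiv u_2$.

{\rm(b)} If $u_1<u_2$ somewhere, then there is a point at which $u_1<u_2$, $u_1\le5/6$ and $u_2\ge-5/6$.

{\rm(c)} There is $\gamma>0$ such that, if $u<-\tau$ in $B_R(x)$, then $1+u(x)$ and $1+w(x)$ are at most $12e^{-\gamma R}$. The symmetric statement holds if $u>\tau$ in $B_R(x)$.
\end{lem}

\begin{proof}
Part (a) holds because $K>0$ and $g$ is strictly increasing on $[-1,1]$.

Suppose that (b) fails, and let $S=\sup(u_2-u_1)>0$. Wherever $u_1<u_2$, both values lie in $(5/6,1]$ or both lie in $[-1,-5/6)$. Thus $g(u_2)-g(u_1)\le S/2$ everywhere, and~\eqref{integral} gives $S\le S/2$, which is absurd.

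For (c), choose $\gamma>0$ with $\int G_i(z)e^{\gamma|z|}dz\le\sqrt{3/2}$ for $i=1,2$. Let $\omega(y)=e^{-\gamma(R-|y-x|)_+}$, so that $G_i*\omega\le\sqrt{3/2}\,\omega$, and let $S=\sup\,(1+u)/\omega<+\infty$. We have $1+g(u)\le(1+u)/2$ in $B_R(x)$ and $1+g(u)\le2$ elsewhere, whence $1+g(u)\le(S/2+2)\,\omega$. By~\eqref{integral}, $S\le\frac32(S/2+2)$. So $S\le12$, and then also $1+w\le12\,\omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thS}]
Fix $\xi$ with $\xi\cdot e>0$. By~\eqref{sublinear} there is $T>0$ such that
\begin{equation}\label{far}
\text{for $t\ge T$, no point $x$ satisfies both }u(x+t\xi)\le\tau\text{ and }u(x)\ge-\tau.
\end{equation}
Lemma~\ref{comp}(b) then gives $u(\cdot+t\xi)\ge u$ for $t\ge T$. Let $t^*\ge0$ be the smallest nonnegative number such that this inequality holds for all $t\ge t^*$, and assume that $t^*>0$. By Lemma~\ref{comp}(b) there are $t_k\uparrow t^*$ and points $x_k$ with
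$$u(x_k+t_k\xi)<u(x_k),\qquad u(x_k+t_k\xi)\le5/6,\qquad u(x_k)\ge-5/6.$$
A subsequence of $u(x_k+\cdot)$ converges to a solution $U$. It satisfies $U(\cdot+t^*\xi)\ge U$, with equality at $0$, and $|U(0)|\le5/6$. By Lemma~\ref{comp}(a), $U$ is periodic with period $t^*\xi$. Take an integer $m$ with $mt^*\ge T$. Both $u(x_k)$ and $u(x_k+mt^*\xi)$ tend to $U(0)\in(-\tau,\tau)$, contradicting~\eqref{far}.

Hence $t^*=0$, and $\partial_\xi u\ge0$ whenever $\xi\cdot e>0$. By continuity this also holds for all $\xi\perp e$, and so $\partial_\xi u=0$ for such $\xi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thG}{\rm(i)}]
Condition~\eqref{uniform} implies~\eqref{sublinear} with $e=e_N$, so $u$ is a nondecreasing function of $x_N$. By Lemma~\ref{comp}(a), $|u|<1$. Therefore $u_{x_N}=K*(g'(u)u_{x_N})>0$.
\end{proof}

In particular $\phi'>0$. By~\eqref{integral}, the function $\psi=\phi-\lambda_1^{-1}\phi''$ also satisfies $\psi'>0$.

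\begin{proof}[Proof of Theorem~\ref{thL}]
Suppose that the limit is $1$, and choose $A$ such that $u>5/6$ for $|x_N|\ge A$. Let $\phi_t(x)=\phi(x_N-t)$. For large $t$ we have $\phi_t<-5/6$ in $\{x_N\le A\}$, so $u\ge\phi_t$ by Lemma~\ref{comp}(b). Assume that $t^*=\inf\{t:u\ge\phi_t\}$ is finite. For $t_k\uparrow t^*$, Lemma~\ref{comp}(b) gives points $x_k$ with $|x_{k,N}|\le A$ and $u(x_k)<\phi_{t_k}(x_k)$. A limit $U$ of the functions $u(x'+x_k',x_N)$ touches $\phi_{t^*}$ from above, so $U\equiv\phi_{t^*}$. This is impossible, since $U\ge5/6$ for $x_N\le-A$. Thus $t^*=-\infty$ and $u\equiv1$.
\end{proof}

\section{Non-planar fronts}\label{secN}

In this section $0\le\beta<\sqrt8$. We first glue three copies of $\phi$ at a distance where their interaction energy has a nondegenerate local maximum. We then bifurcate from the resulting front, as Dancer~\cite{da} did from ground states of second order equations.

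\begin{lem}\label{three}
Equation~\eqref{ode} has an odd solution $\Theta$ with $\Theta(\pm\infty)=\pm1$ and $\|\Theta\|_{L^\infty}<\sqrt5$ such that $\mathcal L=F'(\Theta)$, acting on odd functions in $L^2(\R)$, is invertible and has exactly one negative eigenvalue, counted with multiplicity.
\end{lem}

\begin{proof}
For large $\ell$, with a dot standing for $\partial_\ell$, set
$$U=\phi(x+\ell)-\phi(x)+\phi(x-\ell),\qquad Z=\dot U=\phi'(x+\ell)-\phi'(x-\ell),\qquad E=F(U).$$
These functions are odd, $F'(U)Z=\dot E$, and $\|Z\|_{L^2}^2\to2\int(\phi')^2$ as $\ell\to+\infty$.

\step{Step 1: the interaction.} The identity $(p+q+r)^3-p^3-q^3-r^3=3(p+q)(q+r)(r+p)$ gives
$$E=3\,[\phi(x+\ell)-\phi(x)]\,[\phi(x-\ell)-\phi(x)]\,[\phi(x-\ell)+\phi(x+\ell)].$$
For $x\ge0$, the three factors and their derivatives in $x$ and $\ell$ are respectively $O(e^{-ax})$, $O(e^{-a(x-\ell)_+})$ and $O(e^{-a(\ell-x)_+})$. Hence $E$ and its derivatives of order at most two are $O(e^{-a\ell})$ in $L^\infty$ and $O(\eps_\ell)$ in $L^2$, where $\eps_\ell=\ell e^{-a\ell}$. Let
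$$\kappa_0(\ell)=\int_\R EZ=-2\int_\R E(y+\ell)\,\phi'(y)\,dy.$$
For each fixed $y$,~\eqref{tail} gives $E(y+\ell)=-V(y)\Re(c_0e^{-\mu(y+\ell)})+O(e^{-2a\ell})$, and this can be differentiated in $\ell$. By dominated convergence and~\eqref{I},
\begin{equation}\label{inter}
\kappa_0=2\Re(c_0Ie^{-\mu\ell})+o(e^{-a\ell}),\qquad\dot\kappa_0=-2\Re(\mu c_0Ie^{-\mu\ell})+o(e^{-a\ell}).
\end{equation}

\step{Step 2: coercivity.} We claim that, for large $\ell$ and with $c>0$ independent of $\ell$,
\begin{equation}\label{coercive}
\langle F'(U)z,z\rangle\ge c\|z\|_{H^2}^2\quad\text{for all odd }z\in H^2(\R)\text{ with }\int zZ=0.
\end{equation}
Take smooth functions $\chi_{-1},\chi_0,\chi_1$ with $\sum\chi_j^2=1$ and with first and second derivatives $O(1/\ell)$, supported respectively in $(-\infty,-\ell/3]$, $[-2\ell/3,2\ell/3]$ and $[\ell/3,+\infty)$. Then
$$\langle F'(U)z,z\rangle=\sum_j\langle F'(U)\chi_jz,\chi_jz\rangle+o(1)\|z\|_{H^2}^2,$$
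and $U^2=\phi(x-j\ell)^2+o(1)$ on the support of $\chi_j$. Oddness and orthogonality give $\int z\,\phi'(x-j\ell)=0$ for $j=-1,0,1$, so $\int\chi_jz\,\phi'(x-j\ell)=o(1)\|z\|_{L^2}$. Applying Lemma~\ref{nondeg} to each $\chi_jz$ proves~\eqref{coercive}.

By the Lax-Milgram theorem, it follows that for odd $f\in L^2$ and $\alpha\in\R$ the problem
\begin{equation}\label{linear}
F'(U)z-\rho Z=f,\qquad\int zZ=\alpha
\end{equation}
has a unique solution $(z,\rho)$ with $z\in H^4$ odd and $\rho\in\R$. Moreover $\|z\|_{H^4}+|\rho|\le C(\|f\|_{L^2}+|\alpha|)$.

\step{Step 3: reduction.} We have $F(U+z)=E+F'(U)z+3Uz^2+z^3$. The contraction principle and the implicit function theorem give an odd function $z$ and a number $\rho$, smooth in $\ell$, such that
$$F(U+z)=\rho Z,\qquad\int zZ=0,\qquad\|z\|_{H^4}+|\rho|\le C\eps_\ell.$$
Differentiation in $\ell$ yields
\begin{equation}\label{diff}
F'(U+z)(Z+\dot z)=\dot\rho Z+\rho\dot Z,\qquad\int\dot zZ=-\int z\dot Z.
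\end{equation}
As $F'(U+z)Z=O(\eps_\ell)$ in $L^2$, the estimate for~\eqref{linear} gives $\|\dot z\|_{H^4}\le C\eps_\ell$. Now
$$\kappa(\ell):=\rho\|Z\|_{L^2}^2=\kappa_0+\int z\dot E+\int(3Uz^2+z^3)Z.$$
The last two terms and their derivatives are $O(\eps_\ell^2)$, so $\kappa$ also satisfies~\eqref{inter}. Since $c_0I\ne0$ and $b>0$, there are arbitrarily large $\ell$ with $\kappa(\ell)=0$ and $\dot\kappa(\ell)<0$.

\step{Conclusion.} For such $\ell$, the function $\Theta=U+z$ solves~\eqref{ode}, and $\|\Theta\|_{L^\infty}\le\|\phi\|_{L^\infty}+o(1)<\sqrt5$. By~\eqref{diff}, $Y=Z+\dot z$ satisfies $\mathcal LY=\dot\rho Z$, with $\dot\rho<0$ and $\int YZ>0$. The space of odd $H^2$ functions is thus the direct sum of $\R Y$ and $\{\zeta:\int\zeta Z=0\}$, and this sum is orthogonal for the quadratic form of $\mathcal L$. The form is negative on the first space, and by~\eqref{coercive} it is coercive on the second. The lemma follows.
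\end{proof}

\begin{proof}[Proof of Theorem~\ref{thG}{\rm(ii)}]
For $t\ge0$ consider, on odd functions, the operator
$$\mathcal L_t=\mathcal L+t(\beta-2\partial_x^2)+t^2.$$
We have $\mathcal L_t\ge\mathcal L_s+t^2-s^2$ for $t>s\ge0$. The bottom of the spectrum of $\mathcal L_t$ is therefore continuous and strictly increasing, and it vanishes at a unique $t_*>0$. The second min-max value of $\mathcal L_{t_*}$ is at least that of $\mathcal L$, which is positive. Hence $0$ is a simple eigenvalue of $\mathcal L_{t_*}$, with an eigenfunction $\chi$. The operators $\mathcal L_{j^2t_*}$ are invertible for $j=0$ and for $j\ge2$.

We look for $u=\Theta(x_N)+z(x_N,\sqrt t\,x_1)$, where $z(x,y)$ is defined on $\R\times(\R/2\pi\mathbb Z)$, odd in $x$ and even in $y$. With $\Delta_t=\partial_x^2+t\partial_y^2$, equation~\eqref{eq} becomes
$$\mathcal G(t,z):=\Delta_t^2z-\beta\Delta_tz+(3\Theta^2-1)z+3\Theta z^2+z^3=0.$$
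The map $\mathcal G$ is smooth from $(0,+\infty)\times H^4$ to $L^2$, within this symmetry class, and $\mathcal G(t,0)=0$. The operator $D_z\mathcal G(t_*,0)$ is symmetric, and it is a compact perturbation of the isomorphism $\Delta_{t_*}^2-\beta\Delta_{t_*}+2$. It acts as $\mathcal L_{j^2t_*}$ on the mode $\cos(jy)$. So its kernel is spanned by $z_0=\chi(x)\cos y$, and its range is $z_0^\perp$. Finally,
$$\langle\partial_tD_z\mathcal G(t_*,0)z_0,z_0\rangle=\pi\int_\R\big(2(\chi')^2+(\beta+2t_*)\chi^2\big)>0.$$
These are the hypotheses of the Crandall-Rabinowitz theorem~\cite[Theorem 1.7]{cr}. It provides zeros $(t_s,z_s)$ of $\mathcal G$ with $t_s\to t_*$ and $z_s=sz_0+o(s)$ in $H^4$ as $s\to0$.

Functions in $H^4$ tend to $0$ as $|x|\to+\infty$, uniformly in $y$. For small $s\ne0$, the corresponding $u$ is thus a smooth solution satisfying~\eqref{uniform} and $\|u\|_{L^\infty}<\sqrt5$, and it does depend on $x_1$. A one-dimensional function satisfying~\eqref{uniform} depends on $x_N$ only, so $u$ is not one-dimensional.
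\end{proof}

\section{Minimizers and monotone solutions}\label{secM}

We assume again that $\beta\ge\sqrt8$, with $N\ge2$, and we use the notation of Section~\ref{secR}. The first two lemmas adapt classical arguments: the density estimate of Caffarelli and C\'ordoba~\cite{cc}, and the convergence to the perimeter~\cite{mo}, known for second order energies from~\cite{cdfl,fm,hps}.

\begin{lem}\label{density}
Let $u$ be a minimizer, $x\in\R^N$ and $r\ge1$. Then $J(u,B_r(x))\le Cr^{N-1}$. If $\pm u(x)\ge-\tau$, then $\int_{B_r(x)}(1\pm u)^2\ge cr^N$. Here $c,C>0$ depend only on $N$ and $\beta$.
\end{lem}

\begin{proof}
Take $x=0$ and the sign $+$. Set $z=1+u$, $M(r)=\int_{B_r}z^2$ and $\delta(r)=M(r+2)-M(r-1)$. Let $\eta$ be a cut-off function equal to $1$ in $B_r$ and supported in $B_{r+1}$, with derivatives bounded independently of $r$. The function $z$ solves the linear equation $\Delta^2z-\beta\Delta z=u(1-u)z$. Comparison with $-1+(1-\eta)z$ and interior estimates give
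$$J(u,B_{r+1})\le C\|z\|_{H^2(B_{r+1}\setminus B_r)}^2\le C\delta(r)\le Cr^{N-1}.$$

Let $\vartheta=\min\{1,(1+2u)_+\}$. Then $\vartheta\le4z^2$ and $|\nabla\vartheta|\le C(|\nabla u|^2+W(u))$. Sobolev's inequality for $\eta\vartheta$ yields $|B_r\cap\{u\ge0\}|^{1-1/N}\le C\delta(r)$. Since $z^2\le4W(u)$ in $\{u<0\}$, we get
$$M(r)\le C\big(\delta(r)^{N/(N-1)}+\delta(r)\big).$$
If $u(0)\ge-\tau$, then $M(1)\ge c$ by the gradient bound. Hence $\delta(r)\ge cM(r)^{1-1/N}$, and so $M(r+2)^{1/N}\ge M(r-1)^{1/N}+c$ for $r\ge2$. Iterating gives $M(r)\ge cr^N$.
\end{proof}

\begin{lem}\label{blowdown}
Let $u$ be a minimizer, $x_k\in\R^N$ and $r_k\to+\infty$. A subsequence of $u_k=u(x_k+r_k\,\cdot)$ converges in $L^1_{loc}$ to $1_E-1_{\R^N\setminus E}$, where $E$ has locally minimal perimeter.
\end{lem}

\begin{proof}
With $\eps=1/r_k$, the function $u_k$ is a minimizer of
$$J_\eps(v,\Omega)=\int_\Omega\Big(\frac{\eps^3}2|D^2v|^2+\frac{\beta\eps}2|\nabla v|^2+\frac{W(v)}\eps\Big).$$
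Its energy is locally bounded by Lemma~\ref{density}. Since $\beta>0$, the Modica-Mortola compactness theorem~\cite{mo} gives the convergence, with $E$ of locally finite perimeter. Let $\sigma>0$ be the infimum of $J(\phi_0,\R)$ over smooth functions $\phi_0$ equal to $\pm1$ near $\pm\infty$.

\step{Step 1: lower bound.} Consider first functions $v_k$ of one variable, with bounded energy, converging in $L^1$ to a step function with values $\pm1$. Then $\eps v_k'\to0$ in $L^2$. On the two sides of each jump there are thus points where $(v_k,\eps v_k')\to(\pm1,0)$. From these points $v_k$ can be joined to the constants $\pm1$, over a length $\eps$, at a cost $o(1)$. So each jump carries energy at least $\sigma-o(1)$.

Apply this on the lines parallel to a unit vector $e$, using $|D^2u_k|\ge|\partial_e^2u_k|$ and Fatou's lemma. We get $\liminf J_\eps(u_k,\Omega)\ge\sigma|\partial_e1_E|(\Omega)$ for every bounded open set $\Omega$. The left side is superadditive on disjoint open sets, so $e$ may be optimized locally, and
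$$\liminf_{k\to+\infty}J_\eps(u_k,\Omega)\ge\sigma\Per(E,\Omega).$$

\step{Step 2: comparison.} Let $E'$ be a set of locally finite perimeter which coincides with $E$ outside a compact subset of $B_\rho$, where $\Per(E,\partial B_\rho)=0$. Let $\delta>0$. Approximate $E'$ by smooth sets, and compose their signed distances with $\phi_0(\cdot/\eps)$ for nearly optimal $\phi_0$. A diagonal argument gives smooth, uniformly bounded functions $v_k\to1_{E'}-1_{\R^N\setminus E'}$ in $L^1(B_{\rho+\delta})$ with
$$\limsup_{k\to+\infty}J_\eps(v_k,B_{\rho+\delta})\le\sigma\Per(E',\overline{B_{\rho+\delta}}).$$
The set $B_{\rho+\delta}\setminus B_\rho$ contains $\lfloor\delta/\eps\rfloor$ disjoint shells of width $\eps$, and $u_k-v_k\to0$ in $L^2$ there. By averaging, one of these shells $S_k$ satisfies
$$J_\eps(u_k,S_k)+J_\eps(v_k,S_k)+\frac1\eps\int_{S_k}|u_k-v_k|^2\to0.$$
Pass from $v_k$ to $u_k$ across $S_k$ with a cut-off function at scale $\eps$. The energy of the resulting function in $S_k$ is bounded by a constant times the last sum. Minimality gives $J_\eps(u_k,B_\rho)\le J_\eps(v_k,B_{\rho+\delta})+o(1)$. Letting $k\to+\infty$ and then $\delta\to0$, we obtain $\Per(E,B_\rho)\le\Per(E',B_\rho)$.
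\end{proof}

We shall use the Bernstein theorem in the following form, see~\cite{sims},~\cite[Chapter 17]{gi} and~\cite{s}. A nontrivial set $E\subset\R^N$ of locally minimal perimeter is a half-space if $N\le7$, and also if $N=8$ and $1_E$ is nondecreasing in $x_N$.

Let now $u$ be as in Theorem~\ref{thM}, and let $\Gamma=\{|u|\le\tau\}$. If $\Gamma$ is empty, then $u\equiv\pm1$ by Lemma~\ref{comp}(c). So we assume that $\Gamma\ne\emptyset$. For $x\in\Gamma$ and $r\ge1$, let $h(x,r)\in[0,r]$ be the least $h$ for which there is a unit vector $e$ such that, for both signs,
$$\pm u(y)>\tau\quad\text{for all }y\in B_r(x)\text{ with }\pm(y-x)\cdot e>h.$$
We denote such a vector by $e(x,r)$, and we define the nondecreasing function
$$H(r)=\sup_{x\in\Gamma}h(x,r).$$

\begin{lem}\label{flat}
One has $H(r)=o(r)$ as $r\to+\infty$. If $x,y\in\Gamma$, $s\ge1$ and $B_s(y)\subset B_r(x)$, then
\begin{equation}\label{tilt}
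|e(x,r)-e(y,s)|\le8H(r)/s.
\end{equation}
\end{lem}

\begin{proof}
Take any $x_k\in\Gamma$ and $r_k\to+\infty$, and let $u_k$ and $E$ be as in Lemma~\ref{blowdown}. By Lemma~\ref{density}, if $y_k\to y$ and $u_k(y_k)\ge-\tau$, then $E$ has positive measure in every ball centered at $y$. The same holds for the complement of $E$ if $u_k(y_k)\le\tau$. So $E$ is a half-space whose boundary contains $0$, and $h(x_k,r_k)/r_k\to0$ along the subsequence. This proves the first assertion.

Let $\zeta=e(x,r)-e(y,s)$, and suppose that $s|\zeta|>8H(r)$. The point $z=y+s\zeta/(2|\zeta|)$ satisfies
$$(z-y)\cdot e(x,r)=-(z-y)\cdot e(y,s)=s|\zeta|/4>2H(r).$$
As $|(y-x)\cdot e(x,r)|\le H(r)$, we get both $u(z)>\tau$ and $u(z)<-\tau$, which is absurd.
\end{proof}

The key step is to improve $o(r)$ to a power.

\begin{lem}\label{power}
There is $C>0$ such that $H(r)\le C\sqrt r$ for all $r\ge1$.
\end{lem}

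\begin{proof}
{\it Step 1: choice of the ball.} Assume the contrary. The finite numbers
$$M_k=\sup_{r\ge1}\frac{H(r)}{\sqrt r+r/k}$$
then tend to $+\infty$. Choose $x_k\in\Gamma$ and $r_k\ge1$ such that $h_k:=h(x_k,r_k)\ge\frac12M_k(\sqrt{r_k}+r_k/k)$. Since $h_k\le r_k$, we have $r_k\to+\infty$. By Lemma~\ref{flat}, $\eps_k:=h_k/r_k\to0$. For large $k$,
\begin{equation}\label{growth}
h_k\ge\sqrt{r_k},\qquad H(\lambda r_k)\le2h_k\max\{\sqrt\lambda,\lambda\}\quad\text{for all }\lambda\ge1/r_k.
\end{equation}
Monotonicity plays no role in the rest of this proof. For each $k$ we use coordinates in which $x_k=0$ and $e(0,r_k)=e_N$.

\step{Step 2: convergence to a graph.} Let $\Lambda=2^j$ with $j\ge1$. Summing~\eqref{tilt} over dyadic radii and using~\eqref{growth}, we get $|e(0,\Lambda r_k)-e_N|\le32j\eps_k$. Hence
\begin{equation}\label{large}
\pm u(x)>\tau\quad\text{if }x\in B_{\Lambda r_k}\text{ and }\pm x_N>(2+32j)\Lambda h_k.
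\end{equation}
Next let $y\in\Gamma\cap B_{\Lambda r_k}$. Comparing $B_{r_k}(y)$ with $B_{2\Lambda r_k}$ gives $|e(y,r_k)-e_N|\le C_\Lambda\eps_k$. For $\lambda=2^{-i}\ge1/r_k$ with $i\ge0$, another dyadic sum gives $|e(y,\lambda r_k)-e_N|\le C_\Lambda\lambda^{-1/2}\eps_k$. Therefore
\begin{equation}\label{small}
|z_N-y_N|\le C_\Lambda\sqrt\lambda\,h_k\quad\text{for all }z\in\Gamma\cap B_{\lambda r_k}(y).
\end{equation}

Consider the sets
$$\big\{(x'/r_k,\,x_N/h_k):\ x\in\Gamma\cap B_{\Lambda r_k},\ |x'|\le\Lambda r_k/2\big\}.$$
By~\eqref{large} and the continuity of $u$, they are uniformly bounded and, for large $k$, they project onto the closed ball of radius $\Lambda/2$ in $\R^{N-1}$. By~\eqref{small} and $\eps_k\to0$, each of their Hausdorff limits is the graph of a $C^{1/2}$ function. A diagonal argument in $\Lambda$ gives a subsequence and a continuous function $v$ on $\R^{N-1}$ such that
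$$v(0)=0,\qquad|v(X)|\le C(1+|X|)\log(2+|X|),$$
and such that, for any fixed $R,\eta>0$ and all large $k$,
\begin{equation}\label{graph}
\pm u(x)>\tau\quad\text{if }|x|\le Rr_k\text{ and }\pm\big(x_N-h_kv(x'/r_k)\big)\ge\eta h_k.
\end{equation}
Indeed such points are not in $\Gamma$, and the sign of $u$ is found by moving vertically into the region of~\eqref{large}.

\step{Step 3: $v$ is harmonic.} By symmetry, it suffices to show that $v$ is superharmonic in the viscosity sense. If it is not, there are a point $X_0$, numbers $\rho,\eta>0$ and a quadratic polynomial $q$ such that
$$\Delta q>0,\qquad q(X_0)=v(X_0),\qquad q\le v-5\eta\ \text{ on }\{|X-X_0|=\rho\}.$$
Let $A=5\eta+\max_{|X-X_0|\le\rho}(|q|+|v|)$ and
$$\mathcal C_k=\{x:\ |x'-r_kX_0|\le\rho r_k,\ |x_N|\le Ah_k\}.$$
Let $d$ be the signed distance to the graph $x_N=h_kq(x'/r_k)$, positive above it. The curvatures of this graph are $O(h_k/r_k^2)$, its slope near $\mathcal C_k$ is $O(\eps_k)$, and $d=O(h_k)$ in $\mathcal C_k$. By~\cite[Section 14.6]{gt}, $d$ is smooth in $\mathcal C_k$ for large $k$, and there
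$$|\nabla d|=1,\qquad d=x_N-h_kq(x'/r_k)+o(h_k),\qquad\Delta d=-\frac{h_k}{r_k^2}\,(\Delta q+o(1)).$$

Put $\theta=r_k^{-2}$, and define for $t\le\eta h_k$
$$\bar u=\phi(d-t)+\theta,\qquad\bar w=\psi(d-t)+\theta.$$
For large $k$, independently of $t$, this pair is a strict supersolution of~\eqref{system} in $\mathcal C_k$:
\begin{equation}\label{super}
\begin{aligned}
\bar u-\lambda_1^{-1}\Delta\bar u&=\bar w-\lambda_1^{-1}\phi'(d-t)\Delta d>\bar w,\\
\bar w-\lambda_2^{-1}\Delta\bar w&=g(\phi(d-t))+\theta-\lambda_2^{-1}\psi'(d-t)\Delta d>g(\bar u).
\end{aligned}
\end{equation}
To check the last inequality, note that $g(\bar u)\le g(\phi(d-t))+\theta/2$ where $|\phi(d-t)|\ge\tau$. Elsewhere $d-t$ lies in a fixed compact interval, so $-\psi'(d-t)\Delta d\ge ch_k\theta$. This dominates $g(\bar u)-g(\phi(d-t))\le3\theta/2$, because $h_k\to+\infty$.

We claim that $\bar u>u$ and $\bar w>w$ on $\partial\mathcal C_k$, for large $k$ and all $t\le\eta h_k$. By~\eqref{growth}, $e^{-ch_k}=o(\theta)$ for every $c>0$. At boundary points with $d\ge2\eta h_k$, we thus have $\bar u>1$ and $\bar w>1$. Any other boundary point $x$ lies on the bottom or on the lateral side, and it satisfies $x_N\le h_k(v(x'/r_k)-2\eta)$. By~\eqref{graph} and the continuity of $v$, we have $u<-\tau$ in $B_{\eta h_k/2}(x)$. Lemma~\ref{comp}(c) then shows that $u(x)$ and $w(x)$ are less than $-1+\theta$. The claim follows.

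For very negative $t$, both $\bar u$ and $\bar w$ exceed $1$ in $\mathcal C_k$. Increase $t$, and suppose that one of the inequalities $\bar u>u$, $\bar w>w$ in $\mathcal C_k$ first fails at some $t\le\eta h_k$. Then $\bar u\ge u$ and $\bar w\ge w$, and one of the two differences vanishes at an interior point, where its Laplacian is nonnegative. This contradicts~\eqref{system} and~\eqref{super}, since $g$ is nondecreasing. Hence $u<\bar u$ in $\mathcal C_k$ for $t=\eta h_k$. But at the point $(r_kX_0,\,h_k(v(X_0)+\eta/2))$ we have $u>\tau$ by~\eqref{graph}, whereas $\bar u\to-1$. This contradiction proves that $v$ is harmonic.

\step{Conclusion.} Since $v$ grows less than quadratically and $v(0)=0$, we have $v(X)=p\cdot X$ for some $p\in\R^{N-1}$. Apply~\eqref{graph} with $R=1$ and $\eta=1/2$. The unit vector in the direction $(-\eps_kp,1)$ then shows that $h(0,r_k)\le h_k/2$, contrary to the definition of $h_k$.
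\end{proof}

\begin{proof}[Proof of Theorem~\ref{thM}]
By~\eqref{tilt} and Lemma~\ref{power}, for each $z\in\Gamma$ the vectors $e(z,2^j)$ converge to a unit vector $e$, with $|e(z,2^j)-e|\le C2^{-j/2}$ uniformly in $z$. By~\eqref{tilt} again, $e$ does not depend on $z$. Hence, for all $z\in\Gamma$,
$$\pm u(x)>\tau\quad\text{if}\quad\pm(x-z)\cdot e>C(1+|x-z|)^{1/2}.$$
If $u(x)\le\tau$ and $u(y)\ge-\tau$, the segment $[x,y]$ contains a point $z\in\Gamma$. It follows that $(x-y)\cdot e\le2C(1+|x-y|)^{1/2}$. So~\eqref{sublinear} holds, and Theorem~\ref{thS} completes the proof.
\end{proof}

It remains to show that the solutions in Theorem~\ref{thDG} are minimizers. The strategy is that of~\cite{aac,fv,jm}. The first step uses an integral form of the Sternberg-Zumbrun inequality~\cite{sz}; see~\cite{fs,hrsv} for related results on nonlocal equations in the plane.

\begin{proof}[Proof of Theorem~\ref{thDG}]
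{\it Step 1: the profiles.} Let $m=g'(u)$. The positive function $\zeta=u_{x_N}$ satisfies $\zeta=K*(m\zeta)$. Using $2f(x)f(y)\le f(x)^2\zeta(y)/\zeta(x)+f(y)^2\zeta(x)/\zeta(y)$, we get
\begin{equation}\label{stable}
\iint K(x-y)\,m(x)f(x)\,m(y)f(y)\,dx\,dy\le\int mf^2
\end{equation}
for all bounded, compactly supported $f$. This inequality passes to limits of translates. So it holds with $m=g'(U)$, where $U$ is either profile, viewed as a solution in $\R^N$. By assumption, $U$ depends on at most two variables. Multiply $f$ by the indicator function of a large ball in the other variables, and divide by its volume. In the limit we obtain~\eqref{stable} for $U$ in $\R^2$, with the two-dimensional kernel $K$.

Suppose that $U\not\equiv\pm1$, so that $m>0$. The bounded field $Y=m\nabla U$ satisfies $\nabla U=K*Y$. Take $f=\eta|\nabla U|$, where $\eta\ge0$ is Lipschitz with compact support. Since $\int mf^2=\int\eta^2\,Y\cdot(K*Y)$, inequality~\eqref{stable} becomes
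\begin{align*}
&\iint K(x-y)\,\eta(x)\eta(y)\,\big(|Y(x)||Y(y)|-Y(x)\cdot Y(y)\big)\,dx\,dy\\
&\qquad\le\frac12\iint K(x-y)\,(\eta(x)-\eta(y))^2\,Y(x)\cdot Y(y)\,dx\,dy\le C\int_{\R^2}|\nabla\eta|^2.
\end{align*}
With logarithmic cut-off functions $\eta\to1$, the right side tends to $0$. Hence $Y(x)\cdot Y(y)=|Y(x)||Y(y)|$ for all $x,y$, and $U$ is a nondecreasing function of $x\cdot e$ for some unit vector $e$. Its limits as $x\cdot e\to\pm\infty$ are constant solutions satisfying~\eqref{stable}. This excludes the constant $0$, for which $m=3/2$. So each profile is either $\pm1$, or a one-dimensional solution increasing from $-1$ to $1$.

\step{Step 2: minimality.} Fix a ball $B$ and a primitive $\widehat g$ of $g$. On $H^2(\R^N)$, define
$$\mathcal I(\varphi)=\int_{\R^N}\Big(\frac12(\Delta\varphi)^2+\frac\beta2|\nabla\varphi|^2+\varphi^2\Big)-2\int_B\big(\widehat g(u+\varphi)-\widehat g(u)-g(u)\varphi\big).$$
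Up to an additive constant, $s^2-2\widehat g(s)$ equals $W(s)$ on $[-1,1]$, and equals $(|s|-1)^2\le W(s)$ elsewhere. Since $u$ solves~\eqref{eq}, it follows that
$$J(u+\varphi,B)-J(u,B)\ge\mathcal I(\varphi)\quad\text{for all }\varphi\in C_c^\infty(B).$$
As $g$ is bounded, $\mathcal I$ attains its minimum at some $\varphi$. It is enough to show that $\varphi=0$. By the Euler-Lagrange equation, $v=u+\varphi$ is continuous and
\begin{equation}\label{local}
v=K*\big(1_B\,g(v)+1_{\R^N\setminus B}\,g(u)\big).
\end{equation}
In particular $|v|<1$. Moreover, if $U$ is a solution with $U>u$ in $\R^N$ and $U\ge v$ in $\overline B$, then~\eqref{integral} and~\eqref{local} give $U>v$ in $\overline B$. Therefore, along a continuous one-parameter family of solutions lying strictly above $u$, the inequality $U>v$ in $\overline B$ holds for all members as soon as it holds for one.

We first deduce that $u^+>v$ in $\overline B$. This is clear if $u^+\equiv1$. Otherwise $u^+$ increases from $-1$ to $1$ in a direction $e$, and we use the family $u^+(\cdot+te)$, $t\ge0$, which tends to $1$ as $t\to+\infty$. Next we use the family $u(\cdot+te_N)$, $t>0$, which tends to $u^+$. Letting $t\to0$ gives $v\le u$ in $\overline B$. Symmetrically, $v\ge u$ in $\overline B$, and then $v\equiv u$ by~\eqref{local}.

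Thus $u$ is a minimizer, and it is one-dimensional by Theorem~\ref{thM}. The assumption on the profiles is automatic if $N\le3$ or if~\eqref{pointwise} holds, which completes the proof.
\end{proof}

\end{document}
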